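\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Closing minimal submanifolds in $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed Riemannian manifold contains smooth closed immersed minimal submanifolds of every dimension and codimension, after a $C^1$-small perturbation of the metric. They may be required to extend a given minimal disc, and to have nearly equidistributed tangent planes.
\end{abstract}

\section{Introduction}

Small pieces of minimal submanifolds exist in every Riemannian manifold, but closed ones are hard to find. As for the orbits of a flow, one may ask whether a piece can be closed up at the price of a small change in the metric. Throughout the paper, $M$ is a closed connected smooth manifold of dimension $n$, and $2\leq k\leq n-1$. A \emph{submanifold} is a $C^\infty$ immersion of a $k$-manifold, so it has no singular points and no branch points.\\

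\noindent {\bf $C^r$-Closing Problem for minimal submanifolds.} Let $g$ be a smooth metric on $M$ and $D$ be a compact disc in an embedded minimal submanifold. Are there smooth metrics, arbitrarily $C^r$-close to $g$, for which $D$ is part of a closed minimal submanifold?\\

For $r=0$ the answer is yes, because a $C^0$-small conformal factor can make any closed embedded submanifold minimal. For $r\geq 1$, the problem is already difficult if one forgets $D$ and only asks for a dense set of metrics having some closed minimal submanifold. The general existence result comes from min-max theory \cite{almgren,pitts,ss}.

\begin{theorem}[Almgren, Pitts, Schoen--Simon]
Every smooth metric on $M$ admits a nonzero stationary integral $k$-varifold. If $k=n-1$ and $n\leq 7$, it admits a closed embedded minimal hypersurface.
\end{theorem}

For hypersurfaces in the same dimensions, a closing lemma is available at the level of points of $M$. It has the following consequence \cite{imn,mns}.

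\begin{theorem}[Irie--Marques--Neves, Marques--Neves--Song]
If $3\leq n\leq 7$, a $C^\infty$-generic metric has a sequence of closed embedded minimal hypersurfaces whose union is dense, and which is equidistributed in $M$ on average.
\end{theorem}

For $k=2$, Sacks and Uhlenbeck \cite{su} obtain branched minimal spheres when the universal cover of $M$ is not contractible. Singularities of hypersurfaces have been perturbed away for $n=8$ \cite{smale,lw}, and for area-minimizers up to $n=11$ \cite{cms,cmsw}. In higher codimension, singularities of area-minimizers may survive all small smooth perturbations \cite{liu}. When $3\leq k\leq n-2$, we know of no result which provides a smooth closed minimal submanifold for a dense set of metrics on an arbitrary manifold, in any $C^r$ topology with $r\geq 1$.

For geodesics, the $C^1$-Closing Problem was solved by Rifford \cite{rifford}. He uses Poincar\'e recurrence to get a closed curve with small curvature. He then makes this curve exactly geodesic near the points where other strands cross it, and cancels the remaining curvature by a conformal factor whose norm does not depend on the number of crossings. For $k\geq 2$ there is no flow to supply the recurrence, and the crossings may have positive dimension.

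Our purpose is to overcome these two difficulties and to solve the problem for $r=1$, for all $k$ and $n$. Denote by $G$ the bundle of unoriented tangent $k$-planes of $M$, and by $\lambda_g$ its Liouville probability measure, which is the normalized volume on $M$ and is rotation invariant on the fibers. For a compact submanifold $\Sigma$, denote by $\mu_\Sigma$ the image of its normalized area under $x\mapsto T_x\Sigma$. We compare probability measures on $G$ by the Kantorovich distance $\dist$ of a fixed Riemannian metric. A \emph{minimal piece} of a submanifold $S$ is a compact set $D\subsetneq S$, possibly empty, in a neighborhood of which the immersion is a minimal embedding.

\begin{theorem}\label{THM}
Let $g$ be a smooth metric on $M$, $S$ be a closed connected submanifold, $D$ be a minimal piece of $S$, and $\epsilon>0$. Then there are a smooth function $f$ with $\|f\|_{C^1}<\epsilon$ and a closed connected submanifold $\Sigma$ such that:
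\begin{itemize}
\item[(i)] $\Sigma$ is minimal and strictly stable for $e^{2f}g$, and it is embedded if $2k<n$;
\item[(ii)] $\dist(\mu_\Sigma,\lambda_g)<\epsilon$;
\item[(iii)] $\Sigma$ is homologous to $S$ (over $\Z$ if $S$ is oriented, and modulo $2$ otherwise);
\item[(iv)] $\Phi(D)\subset\Sigma$ for a diffeomorphism $\Phi$ of $M$ with $\|\Phi-Id\|_{C^2}<\epsilon$.
\end{itemize}
\end{theorem}

The idea is to replace recurrence by a matching argument. The mean curvature of a small torus can be balanced by many tiny catenoidal necks. When the torus is moved over the frame bundle, each position of a neck occurs as often as the opposite position. Finitely many tori can therefore be glued along their necks into a closed, almost minimal submanifold, to which we apply Rifford's perturbation scheme.

Pulling back the metric by $\Phi$ answers the Closing Problem, for more general pieces than discs.

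\begin{corollary}\label{COR1}
Let $g$ be a smooth metric and $D$ be a compact connected domain in an embedded minimal submanifold having a nowhere vanishing normal field. Then there are smooth metrics, arbitrarily $C^1$-close to $g$, for which $D$ is contained in a closed minimal submanifold.
\end{corollary}

The submanifolds of Theorem \ref{THM} persist under $C^1$ perturbations, which gives generic statements.

\begin{corollary}\label{COR2}
Let $S$ be a closed connected submanifold and $\epsilon>0$. Every metric $g$ in a $C^1$-open and dense set of smooth metrics has a smooth closed connected minimal submanifold $\Sigma$, homologous to $S$, with $\dist(\mu_\Sigma,\lambda_g)<\epsilon$. Moreover, for any $p\in(k,\infty)$, a generic metric $g$ of class $C^1$ has closed connected minimal immersions $\Sigma_j$ of class $W^{2,p}$ with $\mu_{\Sigma_j}\to\lambda_g$.
\end{corollary}

Our results have two limitations. When $2k\geq n$, the submanifolds are only immersed. In addition, we have no control on the second derivatives of $f$, so curvature bounds are not preserved. We leave the following statement open.\\

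\noindent {\bf Conjecture.} The $C^r$-Closing Problem for minimal submanifolds has a positive answer for every $r$.\\

Section \ref{Sobstacles} adapts the method of \cite{rifford}, whose conformal factor goes back to Figalli and Rifford \cite{fr}. Section \ref{Salmost} constructs closed submanifolds with small mean curvature, for the unperturbed metric. There, the use of Green's functions to model catenoidal necks is borrowed from doubling constructions such as that of Kapouleas \cite{kapouleas}. Closing up by matching equidistributed pieces is an idea of Kahn and Markovic \cite{km}, and the passage from an invariant measure to a finite graph through a rational linear system is as in Bowen \cite{bowen}. The theorem and its corollaries are proved in Section \ref{Sproof}, and the appendix contains the proofs of two technical lemmas.\\

\noindent Notations: The mean curvature vector $H$ is the trace of the second fundamental form, and $\Delta$ is the Laplacian of the normal connection. We set $\|f\|_{C^1}:=\sup|f|+\sup|\nabla f|$. We fix a smooth function $\psi:\R\to[0,1]$ with $\psi=1$ on $(-\infty,1/2]$, $\psi=0$ on $[1,\infty)$ and $|\psi'|\leq 3$. For an immersion $\iota:\Sigma\to M$ and a normal field $u$, the \emph{normal graph} of $u$ is $\iota_u(x):=\exp_{\iota(x)}u(x)$. We denote by $Z(\iota)$ the set of $x\in\Sigma$ such that $\iota(x)=\iota(x')$ for some $x'\neq x$. We call $\iota$ \emph{self-transverse} if, for each such pair, the two tangent planes span the tangent space of $M$.

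\section{Removing mean curvature with obstacles}\label{Sobstacles}

\subsection{Statement of the result}

When we perturb the metric near one sheet of a submanifold, all the other sheets are obstacles. The point of the next result is that the bound on $f$ depends neither on their number nor on the angles at which they cross.

\begin{proposition}\label{PROPremove}
Let $\iota:\Sigma\to M$ be a closed submanifold with $|H|<\delta$, and $D$ be a minimal piece of it. Then there is a self-transverse immersion $\iota'$, arbitrarily close to $\iota$ in $C^1$ on $\Sigma$ and in $C^2$ near $D$, which is minimal and strictly stable for a smooth metric $e^{2f}g$ with $\|f\|_{C^1}<9\delta$.
\end{proposition}

It follows by applying Lemma \ref{LEMcross} and then Lemma \ref{LEMfactor}, with $3\delta$ in place of $\delta$. These are the counterparts of \cite[\S 2.4]{rifford} and \cite[\S 2.2]{rifford} respectively.

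\subsection{Removing mean curvature away from the obstacles}

\begin{lemma}\label{LEMfactor}
Let $\iota:\Sigma\to M$ be closed and self-transverse, with $|H|<\delta$ on $\Sigma$ and $H=0$ near $Z(\iota)$. Then $\iota$ is minimal and strictly stable for a smooth metric $e^{2f}g$ with $\|f\|_{C^1}<3\delta$.
\end{lemma}

\begin{proof}
The pairs $x\neq x'$ with $\iota(x)=\iota(x')$ form a compact manifold, which is empty or has dimension $2k-n<k$. Hence $Z:=Z(\iota)$ is compact and has measure zero. Let $O\subset\Sigma$ be an open set whose closure avoids $Z$. For small $t>0$, the map $(x,y)\mapsto\exp_{\iota(x)}y$ embeds the set of normal vectors with $x\in O$ and $|y|<2t$. This tube meets $\iota(\Sigma)$ only along its zero section.

Take $O$ containing the support of $H$ and set
$$
f_1\bigl(\exp_{\iota(x)}y\bigr):=\frac1k\,\psi\bigl(|y|/t\bigr)\,\langle H(x),y\rangle
$$
in the tube, and $f_1:=0$ elsewhere. Then $f_1$ is smooth and $\|f_1\|_{C^1}\leq 4\delta/k+O(t)$. Along all of $\Sigma$ we have $f_1=0$ and $k\nabla f_1=H$. The mean curvature for $g_1:=e^{2f_1}g$ is $e^{-2f_1}\bigl(H-k(\nabla f_1)^\perp\bigr)$, so it vanishes.

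For some $C_1>0$, the second variation of the area for $g_1$ satisfies $Q_1(v)\geq\|v\|_{H^1}^2-C_1\|v\|_{L^2}^2$ for all normal fields $v$. Choose $\zeta\in C_c^\infty(\Sigma\setminus Z)$ with $0\leq\zeta\leq1$. If the measure of $\{\zeta<1\}$ is small enough, the H\"older and Sobolev inequalities give
$$
C_1\int_{\{\zeta<1\}}|v|^2\leq\frac12\|v\|_{H^1}^2 .
$$
Define $f_2:=C_1\zeta(x)\psi(|y|/t')|y|^2$ in a tube of radius $2t'$ over a neighborhood of the support of $\zeta$, and $f_2:=0$ elsewhere. This function and its gradient vanish along $\Sigma$, and $\|f_2\|_{C^1}=O(t')$. Thus $\iota$ is minimal for $e^{2f_2}g_1$, with second variation
$$
Q_1(v)+2kC_1\int\zeta|v|^2\geq\frac12\|v\|_{H^1}^2 .
$$
We take $f:=f_1+f_2$, with $t$ and then $t'$ small.
\end{proof}

\subsection{Clearing the crossings}

\begin{lemma}\label{LEMcross}
Under the assumptions of Proposition \ref{PROPremove}, there is a self-transverse immersion $\iota'$, arbitrarily close to $\iota$ in $C^1$ on $\Sigma$ and in $C^2$ near $D$, whose mean curvature has norm less than $3\delta$ and vanishes near $Z(\iota')$.
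\end{lemma}

Making $\iota$ minimal near its crossings displaces the crossings, so we use a fixed point argument.

\begin{proof}
Let $D_1$ be a compact neighborhood of $D$ near which $\iota$ is a minimal embedding. Two distinct points with the same image cannot both lie in $D_1$. By the multijet transversality theorem, a $C^\infty$-small perturbation which fixes $D_1$ makes $\iota$ self-transverse. We assume this done. We also assume that $Z(\iota)\neq\emptyset$, since otherwise the proof is finished.

Fix $p\in(k,\infty)$, so that $W^{2,p}$ embeds compactly in $C^1$. For a small normal field $u$, transport the mean curvature of $\iota_u$ back along the geodesics from $\iota(x)$ to $\iota_u(x)$, and project it to the normal bundle of $\iota$. Call the result $\mathcal H(u)$. For $u$ small in $C^1$, the mean curvature of $\iota_u$ has pointwise norm at most $2|\mathcal H(u)|$. The operator $\mathcal H$ is quasilinear and elliptic. It is a smooth map from a neighborhood of $0$ in $W^{2,p}$ to $L^p$, with $\mathcal H(0)=H$ and with Fredholm derivative.

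Since $Z(\iota)$ is a compact null set, the smooth normal fields with compact support in $\Sigma\setminus Z(\iota)$ are dense in $L^p$. Hence some finite-dimensional space $E$ of such fields is a complement to the range of $d\mathcal H(0)$. By the implicit function theorem, there is a continuous map $w\mapsto(u(w),b(w))\in W^{2,p}\times E$, defined for small $w\in L^p$ and vanishing at $0$, such that
\begin{equation}\label{ift}
\mathcal H\bigl(u(w)\bigr)=H-w+b(w).
\end{equation}

Let $B$ be the closed ball of small radius $\rho$ in $W^{2,p}$. It is convex, and compact for the $C^1$ topology. For $v\in B$, the $C^1$ immersion $\iota_v$ is self-transverse. So $Z(\iota_v)$ is a compact null set which depends continuously on $v$ for the Hausdorff distance. If $\rho$ is small, it avoids the supports of the elements of $E$. The functions
$$
v\in B\longmapsto\vol\bigl\{x\in\Sigma\ \vert\ d(x,Z(\iota_v))\leq4\eta\bigr\}
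$$
are upper semicontinuous and decrease to $0$ as $\eta\downarrow0$. By Dini's theorem, they converge uniformly.

Let $\chi_v$ be the function $\psi\bigl(d(\cdot,Z(\iota_v))/3\eta\bigr)$, averaged against a fixed smooth probability kernel of range $\eta/2$. Then $\chi_v:\Sigma\to[0,1]$ is smooth and depends continuously on $v$. It equals $1$ near $Z(\iota_v)$ and vanishes at distance at least $4\eta$ from this set. Therefore $\|\chi_vH\|_{L^p}\to0$ as $\eta\to0$, uniformly in $v\in B$. For small $\eta$, the map $v\mapsto u(\chi_vH)$ is a continuous map from $B$ to itself. By Schauder's theorem it has a fixed point $u$, and (\ref{ift}) reads
$$
\mathcal H(u)=(1-\chi_u)H+b,
$$
where $b\in E$ is as small as we wish.

The right-hand side is smooth, so $u$ is smooth by elliptic regularity. It also vanishes near $Z(\iota_u)$ and has norm less than $3\delta/2$. Finally, on $D_1$ we have $\mathcal H(0)=0$ and $\mathcal H(u)=b$. The interior Schauder estimates then show that $u$ is small in $C^2$ near $D$ when $\rho$ and $\eta$ are small. We take $\iota':=\iota_u$.
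\end{proof}

\section{Closed submanifolds with small mean curvature}\label{Salmost}

\subsection{Statement of the result}

In this section the metric $g$ is not perturbed.

\begin{proposition}\label{PROPalmost}
Let $S$ be a closed connected submanifold, $D$ be a minimal piece of $S$, and $\delta>0$. Then there is a closed connected submanifold $\Sigma$, homologous to $S$ and containing a neighborhood of $D$ in $S$, such that
$$
|H|<\delta\ \mbox{ on }\Sigma\qquad\mbox{and}\qquad\dist(\mu_\Sigma,\lambda_g)<\delta .
$$
\end{proposition}

In Section \ref{SECnecks} we explain how to trade mean curvature for necks. In Sections \ref{SECtori} and \ref{SECmatch} we build closed, almost minimal submanifolds out of small tori. In Section \ref{SECcap} we attach many of these to $S$.

\subsection{Opening necks}\label{SECnecks}

A \emph{flag} is a triple $\xi=(x,P,\nu)$, where $P\subset T_xM$ is an oriented $k$-plane and $\nu$ is a unit vector orthogonal to $P$. The \emph{opposite} flag $\bar\xi$ is obtained by reversing both $\nu$ and the orientation of $P$. We denote by $\phi_t(\xi)$ the parallel transport of $\xi$ to the point $\exp_x(t\nu)$, along the geodesic with initial velocity $\nu$.

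For $0<s\leq\rho$, set
$$
h_s(\rho):=\int_s^\rho\Bigl((t/s)^{2k-2}-1\Bigr)^{-1/2}dt\ \leq\ s\,\mathrm{arccosh}(\rho/s)\ \leq\ \rho .
$$
The half-catenoid $\mathcal C(\xi,s)$ is parametrized, and oriented, by
$$
y\in P,\ |y|\geq s\ \longmapsto\ \exp_x\bigl(y+h_s(|y|)\,\nu\bigr).
$$
We only use it for small $|y|$. The two halves $\mathcal C(\xi,s)$ and $\mathcal C(\bar\xi,s)$ join along the \emph{waist} $\{|y|=s\}$ into a smooth oriented submanifold. The Euclidean catenoid is minimal and its second fundamental form is $O(1/|y|)$. Along it, in normal coordinates, $g$ is Euclidean up to $O(|y|^2)$ and the Christoffel symbols are $O(|y|)$. Hence, uniformly in $\xi$ and $s$,
\begin{equation}\label{Hcat}
|H|=O(|y|)\qquad\mbox{on }\mathcal C(\xi,s).
\end{equation}
A boundary component of a submanifold is a \emph{neck of type $\xi$ and size $s$} if it has $\mathcal C(\xi,s)\cap\{|y|\leq4s\}$ as a collar.

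Let $\sigma$ be the area of the unit sphere of $\R^k$, and let
$$
\Gamma(y):=\frac1\sigma\int_1^{|y|}t^{1-k}\,dt,
$$
so that $\Delta\Gamma$ is the Dirac mass at $0$. Near a point $x$ of a submanifold $S$, we trivialize the normal bundle by radial parallel transport. If $S$ is not oriented, we orient $T_xS$ arbitrarily. The next lemma is proved in Appendix \ref{APPnecks}.

\begin{lemma}\label{LEMnecks}
Let $S$ be a compact submanifold and $c,C,\delta>0$. Suppose that for each $\ell$ in a sequence tending to $0$ we are given a finite set $\mathcal X\subset S$ and a smooth normal field $u$ on $S\setminus\mathcal X$. Assume that $\mathcal X$ and the support of $u$ stay away from $\partial S$, and that:
\begin{itemize}
\item[(H1)] the points of $\mathcal X$ are at mutual distance at least $3c\ell$ in $S$;
\item[(H2)] outside the balls of radius $c\ell/2$ centered on $\mathcal X$, we have $|H+\Delta u|\leq\delta$ and $|\nabla^ju|\leq C\ell^{2-j}$ for $j\leq2$;
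\item[(H3)] for each $x\in\mathcal X$, there are a normal vector $a_x\neq0$ and a smooth map $R_x$, from $\{y\in T_xS\,\vert\,|y|\leq c\}$ to the normal space at $x$, such that $|a_x|+\|R_x\|_{C^3}\leq C$, $|H(x)+\Delta R_x|\leq\delta$, and
$$
\ell^{-2}u\bigl(\exp^S_x(\ell y)\bigr)=\Gamma(y)\,a_x+R_x(y)+o(1)
$$
in $C^3$ on every fixed annulus $\{\eta\leq|y|\leq c\}$, uniformly in $x$.
\end{itemize}
Then, for small $\ell$, one can remove a small disc around each $x\in\mathcal X$ and move the rest of $S$ by $O(\ell)$, to obtain a submanifold $\hat S$ such that:
\begin{itemize}
\item[(i)] $|H|<2\delta$ on $\hat S$, and $\hat S$ is the normal graph of $u$ outside the balls of radius $c\ell$ centered on $\mathcal X$;
\item[(ii)] the area of $\hat S$ tends to that of $S$, and $\mu_{\hat S}\to\mu_S$, as $\ell\to0$;
\item[(iii)] the boundary component created at $x$ is a neck, whose size $s$ is given by $\sigma s^{k-1}=|a_x|\ell^k$;
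\item[(iv)] if $R_x(0)=0$ and $dR_x(0)=0$, the type of this neck is $\phi_{-h_s(\ell)}\bigl(x,T_xS,a_x/|a_x|\bigr)$.
\end{itemize}
The conclusions are uniform when $S$ ranges over a compact smooth family and the assumptions hold uniformly.
\end{lemma}

\subsection{A balanced family of tori}\label{SECtori}

Let $\T^k=\R^k/\Z^k$. Fix an embedding $X:\T^k\to\R^{k+1}\subset\R^n$ whose mean curvature $H_0$ never vanishes. For instance, embed $\T^{k-1}$ in $\R^k$ and take the boundary of a thin tubular neighborhood in $\R^{k+1}$. Denote by $dA_0$ its area form, by $P_0(\theta)$ its oriented tangent plane, and set $\nu_0:=H_0/|H_0|$.

Let $\mathcal O$ be a connected component of the bundle of orthonormal frames $e:\R^n\to T_xM$, with its Liouville measure $de$. The flags $(x,eP_0(\theta),e\nu_0(\theta))$ fill a connected component $\mathcal F$ of the space of flags. A flag and its opposite differ by a rotation, so $\xi\mapsto\bar\xi$ preserves $\mathcal F$ and its Liouville measure. Recall that for $v\in\R^n$, the parallel transport of $e$ along $t\mapsto\exp_x(t\,ev)$ defines a flow on $\mathcal O$ which preserves $de$. In particular, $\phi_t$ preserves the Liouville measure of $\mathcal F$.

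\begin{lemma}\label{LEMtori}
For every $\delta>0$, there are a constant $q>0$, a smooth function $w>0$ on $\mathcal O$, and a smooth family of embeddings $S_e:\T^k\to M$, $e\in\mathcal O$, each contained in a small ball and with nowhere vanishing mean curvature. Writing $\nu=H/|H|$, and $J\,d\theta$ for the area form of $S_e$, they satisfy:
\begin{itemize}
\item[(i)] $|H-q\nu/J|<\delta/2$;
\item[(ii)] the map $\Pi(e,\theta):=\bigl(S_e(\theta),T_\theta S_e,\nu\bigr)$ sends $w(e)\,de\,d\theta$ to a multiple of the Liouville measure of $\mathcal F$;
\item[(iii)] the average of the measures $\mu_{S_e}$, with weight $\mathrm{Area}(S_e)\,w(e)\,de$, is within $\delta$ of $\lambda_g$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $r>0$, set $S_e(\theta):=\exp_x\bigl(r\,eX(\theta)\bigr)$. In the normal coordinates given by $e$, dilated by $1/r$, the metric $r^{-2}g$ is Euclidean up to $O(r^2)$. This holds with all derivatives, including those in $e$. Hence $|H|=O(1/r)$ and
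\begin{equation}\label{HdA}
|H|\,dA=r^{k-1}\bigl(1+O(r^2)\bigr)|H_0|\,dA_0 .
\end{equation}
Let $\Pi^0(e,\theta)$ be the parallel transport of $(x,eP_0(\theta),e\nu_0(\theta))$ along the geodesic from $x$ to $S_e(\theta)$. For the same reason, $\Pi$ and $\Pi^0$ differ by $O(r^2)$ with all derivatives.

For each $\theta$, the map $\Pi^0(\cdot,\theta)$ is a measure-preserving diffeomorphism of $\mathcal O$, close to the identity, followed by a natural fibration $\mathcal O\to\mathcal F$. So it sends $de$ to the Liouville measure, both being normalized. Consequently, $\Pi(\cdot,\theta)$ is a submersion which sends $de$ to a measure with smooth density $\kappa(\cdot,\theta)=1+O(r^2)$. Define a volume form on $\T^k$ by
$$
m_e:=\kappa\bigl(\Pi(e,\theta),\theta\bigr)^{-1}|H_0|\,dA_0,
$$
and let $w(e)$ be its total mass. By Fubini's theorem, $\Pi$ sends $m_e\,de$ exactly to a multiple of the Liouville measure.

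By Moser's theorem \cite{moser}, whose construction depends smoothly on parameters, we can reparametrize each $S_e$ so that $m_e$ becomes $w(e)\,d\theta$. This gives (ii). With $q:=r^{k-1}\int|H_0|\,dA_0$, formula (\ref{HdA}) becomes $|H|J=(1+O(r^2))\,q$. Hence $|H-q\nu/J|=O(r)$, which gives (i) for small $r$. Finally, the average in (iii) tends to $\lambda_g$ as $r\to0$, because for each $\theta$ the plane $eP_0(\theta)$ is distributed according to $\lambda_g$.
\end{proof}

\subsection{Matching the necks}\label{SECmatch}

Denote by $\mathcal K(\xi,s)$ the part $\{|y|\leq3s\}$ of the catenoid $\mathcal C(\xi,s)\cup\mathcal C(\bar\xi,s)$.

\begin{lemma}\label{LEMmatch}
Let $\delta>0$. There are arbitrarily small $s>0$ with the following property. For every $\xi\in\mathcal F$, the catenoid $\mathcal K(\xi,s)$ is contained in a closed, connected, oriented, null-homologous submanifold $\Sigma_\xi$ with $|H|<3\delta$ and $\dist(\mu_{\Sigma_\xi},\lambda_g)<2\delta$.
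\end{lemma}

\begin{proof}
We fix the family given by Lemma \ref{LEMtori} and proceed in four steps.\\

\noindent Step 1: Necks on the tori. Let $\beta$ be a Euclidean metric on $\R^k$. Let $\mathcal G_\beta$ be the $\Z^k$-periodic Green's function for $\beta$. It satisfies $\Delta_\beta\mathcal G_\beta=-(\det\beta)^{-1/2}$ outside $\Z^k$, and $\mathcal G_\beta-\Gamma$ is smooth near $0$, where $\Gamma$ is computed with the norm of $\beta$. We fix the additive constant so that $\mathcal G_\beta-\Gamma$ vanishes at $0$. Its differential vanishes there too, because $\mathcal G_\beta$ is even. These functions depend smoothly on $\beta$.

Let $\ell=1/m$, where $m$ is a large even integer. For $\omega=(e,\theta_0)\in\Omega:=\mathcal O\times\T^k$, let $\beta(\theta)$ be the metric induced by $S_e$ at $\theta$, and set
$$
\mathcal X:=\bigl\{\theta_0+\ell j\ \vert\ j\in(\Z/m\Z)^k\bigr\},\qquad
u(\theta):=q\,\ell^2\,\mathcal G_{\beta(\theta)}\Bigl(\frac{\theta-\theta_0}{\ell}\Bigr)\,\nu(\theta).
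$$
Then (H1) holds for some $c>0$ independent of $\ell$ and $\omega$. Outside the balls of radius $c\ell/2$ we have $\Delta u=-q\nu/J+O(\ell)$, so (H2) holds by Lemma \ref{LEMtori} (i). Assumption (H3) holds with $a_x=q\nu(x)$ and $R_x=q(\mathcal G_{\beta(x)}-\Gamma)\nu(x)$.

We fix a large $m$. Lemma \ref{LEMnecks} gives submanifolds $\hat S_\omega$ with $|H|<2\delta$. Each has $m^k$ necks, all of the same size $s=(q\ell^k/\sigma)^{1/(k-1)}$, and their types are
$$
\xi_j(\omega)=\phi_{-h_s(\ell)}\bigl(\Pi(e,\theta_0+\ell j)\bigr).
$$
Equip $\Omega$ with the measure $w(e)\,de\,d\theta_0$. By Lemma \ref{LEMtori} (ii), each map $\xi_j$ sends it to a multiple of the Liouville measure of $\mathcal F$.\\

\noindent Step 2: A finite matching. Let $\gamma>0$ be small. Partition $\mathcal F$ into finitely many Borel cells of positive measure and of diameter less than $\gamma$, so that the opposite $\bar F$ of each cell $F$ is another cell. Up to a null set, partition $\Omega$ into finitely many Borel sets $\Omega_\alpha$ of positive measure and of diameter less than $\gamma$, so that each $\xi_j(\Omega_\alpha)$ lies in a single cell. Let $n_\alpha(F)$ be the number of $j$ such that $\xi_j(\Omega_\alpha)\subset F$, and consider the linear system
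\begin{equation}\label{system}
\sum_\alpha t_\alpha\bigl(n_\alpha(F)-n_\alpha(\bar F)\bigr)=0\qquad\mbox{for every cell }F.
\end{equation}
By Step 1, the measures of the sets $\Omega_\alpha$ form a positive solution. Since the coefficients are integers, there is a positive rational solution arbitrarily close to it. We multiply the latter by a large integer, to get a solution $(t_\alpha)$ in large positive integers.

Choose $\omega_\alpha\in\Omega_\alpha$ and take $t_\alpha$ copies of $\hat S_{\omega_\alpha}$. Every cell contains the types of many necks. By (\ref{system}), we can pair the necks with type in $F$ with the necks with type in $\bar F$.\\

\noindent Step 3: Connectedness. Consider the graph whose vertices are the copies and whose edges are the pairs of necks. All its vertices have the even degree $m^k$, so removing one edge never disconnects a component. Hence exchanging partners between two edges which lie in different components merges these components.

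We first make such exchanges inside cells, until the necks with type in any given cell lie in a single component. Next, for any two cells whose closures meet, we reserve one neck in each of them, using distinct edges for all the reservations. We go through these pairs of cells, and we exchange the partners of the two reserved necks if they still lie in different components. Since $\mathcal F$ is connected, the graph is now connected. Paired necks have types which are opposite up to $O(\gamma)$.\\

\noindent Step 4: Gluing. A neck of type $\xi'$ can be moved to a nearby type $\xi''$. For this, we replace $\mathcal C(\xi',s)$ by $\mathcal C(\xi'',s)$ on $\{|y|\leq3s\}$ and interpolate on $\{3s\leq|y|\leq4s\}$. Since $s$ is fixed and $\mathcal F$ is compact, a move of size $O(\gamma)$ changes the immersion by $O(\gamma)$ in $C^2$.

For small $\gamma$, we can thus give exactly opposite types to all paired necks, while keeping $|H|<3\delta$. Since every cell is used, one pair can be given the prescribed types $\xi$ and $\bar\xi$. Gluing along the waists yields a closed connected oriented submanifold $\Sigma_\xi\supset\mathcal K(\xi,s)$.

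Fill each neck by the disc $\exp_x\{y\in P\,\vert\,|y|\leq s\}$. These discs cancel in pairs, and they turn each copy into a cycle contained in a small ball. So $\Sigma_\xi$ is null-homologous. The estimate on $\mu_{\Sigma_\xi}$ follows from Lemma \ref{LEMtori} (iii) and Lemma \ref{LEMnecks} (ii), provided that $m$ is large, $\gamma$ is small, and the rational solution of (\ref{system}) is close to the real one.
\end{proof}

\subsection{Closing a given submanifold}\label{SECcap}

We first show that every small enough neck can be closed on its own.

\begin{lemma}\label{LEMcap}
For every $\delta>0$, there are $s_0,A_0>0$ with the following property. For every flag $\xi$ and every $s\in(0,s_0]$, there is a compact connected oriented submanifold $N$ whose boundary is a single neck, of type $\xi$ and size $s$, such that
$$
|H|<8\delta,\qquad\dist(\mu_N,\lambda_g)<3\delta,\qquad\mathrm{Area}(N)\geq A_0 .
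$$
Moreover, filling the neck by its disc gives a null-homologous cycle.
\end{lemma}

\begin{proof}
Let $s_1$ be a small size given by Lemma \ref{LEMmatch}. We claim that every plane in $G$ is tangent to some $\mathcal K(\xi',s_1)$, $\xi'\in\mathcal F$, at a point of its waist. Fix $\theta$, write $P_0=P_0(\theta)$ and $\nu_0=\nu_0(\theta)$, and fix a unit vector $b\in P_0$. To a frame $e\in\mathcal O$ at $x$, associate the tangent plane of $\mathcal K\bigl((x,eP_0,e\nu_0),s_1\bigr)$ at $\exp_x(s_1eb)$. As $s_1\to0$, this continuous map converges uniformly to the fibration
$$
e\in\mathcal O\longmapsto e\bigl((P_0\cap b^\perp)\oplus\R\nu_0\bigr)\in G .
$$
Brouwer's theorem, applied along local sections of this fibration, shows that the map is onto for small $s_1$. This proves the claim, and we fix such an $s_1$.

Let $x$ be a point of the waist of $\mathcal K(\xi',s_1)$, and $a$ be a normal vector at $x$ with $0<|a|\leq a_0$. On this catenoid, set
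$$
\mathcal X:=\{x\},\qquad u\bigl(\exp^{\mathcal K}_x(\ell y)\bigr):=\ell^2\psi(|y|)\,\Gamma(y)\,a .
$$
If $a_0$ is a small enough multiple of $\delta$, then (H1)--(H3) hold with $c=1/2$, $R_x=0$, and $4\delta$ in place of $\delta$. They hold uniformly in $\xi'$, $x$ and $a$, so we can fix one small $\ell$ for all these data. Lemma \ref{LEMnecks} modifies $\Sigma_{\xi'}$ only inside the catenoid. It yields a submanifold $N$ with one neck, which satisfies the required estimates and the assertion on homology.

Define $s_0$ by $\sigma s_0^{k-1}=a_0\ell^k$. Given $\xi$ and $s\leq s_0$, write $(x,P,\nu):=\phi_{h_s(\ell)}(\xi)$. By the claim, we can choose $\Sigma_{\xi'}$ tangent to $P$ at $x$, and we orient it by $P$. With $a:=\sigma s^{k-1}\ell^{-k}\nu$, the neck has size $s$ and type $\xi$, by Lemma \ref{LEMnecks} (iii)--(iv).
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROPalmost}]
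It is enough to obtain the conclusion with $8\delta$ in place of $\delta$. Let $s_0$ and $A_0$ be given by Lemma \ref{LEMcap}. Since $D\neq S$, there is a smooth normal field $Y$ on $S$, vanishing near $D$ but not identically zero, with $|Y-H|<\delta/2$.

Let $\varphi$ be a smooth radial probability density supported in the unit ball of $\R^k$. For a large $K$, set $\varphi_K(y):=K^{-k}\varphi(y/K)$ and $\Psi:=\Gamma-\Gamma*\varphi_K$. The function $\Psi$ is radial and satisfies $\Delta\Psi=-\varphi_K$ outside the origin. By the mean value property, it vanishes for $|y|\geq K$.

Take a maximal $\ell$-separated subset of $S$. Its Voronoi cells $V_x$ have diameter at most $2\ell$. Set $a_x:=\ell^{-k}\vol(V_x)\,Y(x)$, and let $\mathcal X$ consist of the points with $a_x\neq0$. Extend each $a_x$ by radial parallel transport, and define
$$
u(x'):=\ell^2\sum_{x\in\mathcal X}\Psi\Bigl(\ell^{-1}(\exp_x^S)^{-1}(x')\Bigr)\,a_x .
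$$
The vectors $a_x$ are bounded, and at each point the sum has $O(K^k)$ nonzero terms. Take $c=1/3$. Outside the balls of radius $c\ell/2$, we have, as $\ell\to0$ with $K$ fixed,
\begin{align*}
\Delta u(x')&=-\sum_{x\in\mathcal X}\varphi_K\Bigl(\ell^{-1}(\exp_x^S)^{-1}(x')\Bigr)\,a_x+o(1)\\
&=-Y(x')+O(1/K)+o(1).
\end{align*}
The second equality compares a Riemann sum with $\int\varphi_K=1$, using $|\nabla\varphi_K|=O(K^{-k-1})$. For $x\in\mathcal X$, set
$$
R_x(y):=-(\Gamma*\varphi_K)(y)\,a_x+\sum_{x'}\Psi\Bigl(y-\ell^{-1}(\exp_x^S)^{-1}(x')\Bigr)\,a_{x'},
$$
where the sum is over the points $x'\neq x$ of $\mathcal X$ within distance $(K+1)\ell$ of $x$. The same computation gives $\Delta R_x=-Y(x)+O(1/K)+o(1)$. So (H1)--(H3) hold if we fix $K$ large and then let $\ell\to0$.

Lemma \ref{LEMnecks} gives a submanifold $\hat S$ with $|H|<2\delta$, which coincides with $S$ near $D$. For small $\ell$, all its necks have size at most $s_0$. To each neck, of type $\xi$ and size $s$, we glue the submanifold given by Lemma \ref{LEMcap} for $\bar\xi$ and $s$. The result $\Sigma$ is closed, connected and homologous to $S$, and it satisfies $|H|<8\delta$.

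As $\ell\to0$, the area of $\hat S$ stays bounded. The number of glued pieces tends to infinity, because $Y\not\equiv0$, and each of them has area at least $A_0$. Since $\dist(\cdot,\lambda_g)$ is convex, we get $\dist(\mu_\Sigma,\lambda_g)<4\delta$ for small $\ell$.
\end{proof}

\section{Proof of Theorem \ref{THM} and of its corollaries}\label{Sproof}

\begin{proof}[Proof of Theorem \ref{THM}]
Apply Proposition \ref{PROPalmost} with $\delta=\epsilon/9$. It gives a closed connected immersion $\iota$ of which $D$ is a minimal piece. Proposition \ref{PROPremove} then gives $\iota'$ and $f$, with $\|f\|_{C^1}<\epsilon$. A self-transverse immersion is injective when $2k<n$, so $\iota'$ satisfies (i). It satisfies (ii) and (iii) if it is close enough to $\iota$ in $C^1$. Near $D$, the map $\iota$ is an embedding and $\iota'$ is arbitrarily $C^2$-close to it. Extending the displacement to a tubular neighborhood and cutting it off, we obtain a diffeomorphism $\Phi$, arbitrarily $C^2$-close to the identity, with $\Phi\circ\iota=\iota'$ on $D$. This proves (iv).
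\end{proof}

\begin{proof}[Proof of Corollary \ref{COR1}]
If $D$ has no boundary, there is nothing to prove. Otherwise, let $D'$ be a slightly larger compact connected domain with smooth boundary, and $\nu$ be a unit normal field on $D'$. For small $\tau$, the map $(x,t)\mapsto\exp_x(t\nu)$ embeds $D'\times[0,\tau]$ in $M$. Rounding the corners of its boundary gives a closed connected submanifold $S$ of which $D$ is a minimal piece. Apply Theorem \ref{THM}. The submanifold $\Phi^{-1}(\Sigma)$ contains $D$ and is minimal for $\Phi^*(e^{2f}g)$. This metric tends to $g$ in the $C^1$ topology as $\epsilon\to0$.
\end{proof}

For the second corollary we need the following lemma, proved in Appendix \ref{APPpersist}. For smoother perturbations it is part of White's theory \cite{white}.

\begin{lemma}\label{LEMpersist}
Let $\iota$ be a closed, strictly stable minimal submanifold for a smooth metric $g$, and let $p\in(k,\infty)$ and $\rho>0$. Every metric $g'$ of class $C^1$ which is $C^1$-close enough to $g$ has a minimal immersion $\iota_u$ with $\|u\|_{W^{2,p}}\leq\rho$. If $g'$ is smooth, so is $u$.
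\end{lemma}

\begin{proof}[Proof of Corollary \ref{COR2}]
Consider the set of $C^1$ metrics $g$ which have a closed connected minimal immersion $\Sigma$ of class $W^{2,p}$, smooth if $g$ is smooth, homologous to $S$ and with $\dist(\mu_\Sigma,\lambda_g)<\epsilon$. Let $\mathcal U_\epsilon$ be its interior. The measures $\mu_\Sigma$ and $\lambda_g$ depend continuously on the metric, and on the immersion in the $C^1$ topology. Hence, by Theorem \ref{THM} and Lemma \ref{LEMpersist}, every smooth metric is a $C^1$ limit of smooth metrics in $\mathcal U_\epsilon$. This proves the first assertion. It also shows that $\mathcal U_\epsilon$ is open and dense in the Baire space of $C^1$ metrics, and the second assertion holds on $\bigcap_j\mathcal U_{1/j}$.
\end{proof}

\appendix

\section{Proof of Lemmas \ref{LEMnecks} and \ref{LEMpersist}}

\subsection{Proof of Lemma \ref{LEMnecks}}\label{APPnecks}

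By (H2), outside the balls of radius $c\ell/2$ the mean curvature of the normal graph of $u$ has norm at most $\delta+O(\ell)$. It remains to modify this graph near a point $x\in\mathcal X$. Write $P:=T_xS$, $a:=a_x$ and $R:=R_x$, and work in normal coordinates of $M$ at $x$. All the estimates below are uniform in $x$.

Let $v$ be a map from a bounded domain of $P$ to $P^\perp$. Its \emph{scaled graph} is the set of points $\ell y+\ell^2v(y)$. If $v$ is bounded in $C^2$, this graph has slope $O(\ell)$ and bounded second derivatives, and the Christoffel symbols are $O(\ell)$ along it. Its mean curvature is therefore
\begin{equation}\label{scaled}
H=\Delta v+O(\ell).
\end{equation}

\noindent Step 1: The outer part. Let $A$ be the second fundamental form of $S$ at $x$, and set $W(y):=R(y)+\frac12A(y,y)$. Then $W$ is bounded in $C^3$, and $|\Delta W|=|\Delta R+H(x)|\leq\delta$. By (H3), over every fixed compact annulus in $\{0<|y|<c\}$, the normal graph of $u$ is the scaled graph of a map
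$$
v_{\rm out}=\Gamma a+W+o(1)\qquad\mbox{in }C^2 .
$$

\noindent Step 2: Flattening. Let $L(y):=W(0)+dW(0)y$. For a large constant $\Lambda$, set
$$
\chi(y):=1-\psi\Bigl(1+\Lambda^{-1}\log\bigl(2|y|/c\bigr)\Bigr),\qquad v_*:=\Gamma a+L+\chi\,(W-L).
$$
Then $\chi=1$ for $|y|\geq c/2$, and $\chi=0$ for $|y|\leq3\eta$, where $\eta:=ce^{-\Lambda/2}/6$. We have $|y||\nabla\chi|+|y|^2|\nabla^2\chi|=O(1/\Lambda)$, while $W-L=O(|y|^2)$ and $d(W-L)=O(|y|)$. Hence
$$
|\Delta v_*|\leq\delta+O(1/\Lambda)\qquad\mbox{for }0<|y|\leq c .
$$
We fix $\Lambda$, independent of $\ell$, so that the right-hand side is at most $3\delta/2$.\\

\noindent Step 3: The inner part. Define $s$ by $\sigma s^{k-1}=|a|\ell^k$. Then $(s/\ell)^{k-1}=O(\ell)$, and
\begin{equation}\label{profile}
\frac{h_s(\ell|y|)-h_s(\ell)}{\ell^2}=\frac{|a|}{\sigma}\int_1^{|y|}\frac{dt}{\sqrt{t^{2k-2}-(s/\ell)^{2k-2}}}=|a|\,\Gamma(y)+o(1)
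\end{equation}
in $C^3$ on fixed annuli.

Choose a rotation of $T_xM$, within $O(\ell)$ of the identity, which sends $P$ to the graph of $\ell\,dW(0)$. If $dW(0)=0$, choose the identity. Apply it to $(P,a/|a|)$, and transport the result along the geodesic from $x$ to $\exp_x(\ell^2W(0))$. This defines a flag $\xi'$, and we set $\xi:=\phi_{-h_s(\ell)}(\xi')$. Since $h_s(\ell)\leq\ell$, the base points of these flags are within $O(\ell)$ of $x$.

On a ball of radius $O(\ell)$, the metric $\ell^{-2}g$ is flat up to $O(\ell^2)$. So normal coordinates at two points of this ball, identified by parallel transport, differ by a translation and by an error whose derivatives of order $j$ are $O(\ell^{3-j})$. Together with (\ref{profile}), this shows that over $\{\eta\leq|y|\leq c\}$ the half-catenoid $\mathcal C(\xi,s)$ is the scaled graph of a map
$$
v_{\rm in}=\Gamma a+L+o(1)\qquad\mbox{in }C^2 .
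$$

\noindent Step 4: Gluing. On $\{2\eta\leq|y|\leq3\eta\}$ we have $v_{\rm in}-v_*=o(1)$ in $C^2$. On $\{c/2\leq|y|\leq3c/4\}$ we have $v_{\rm out}-v_*=o(1)$ in $C^2$. We interpolate on these two annuli with fixed cutoff functions. In this way we pass from $\mathcal C(\xi,s)$, taken down to its waist, to the scaled graph of $v_*$, and then to the normal graph of $u$. This defines $\hat S$.

By (\ref{Hcat}) and (\ref{scaled}), we have $|H|\leq3\delta/2+o(1)$, which proves (i). Since $s/\ell\to0$, the collar $\mathcal C(\xi,s)\cap\{|y|\leq4s\}$ is untouched, which proves (iii). If $R(0)=0$ and $dR(0)=0$, then $\xi'=(x,P,a/|a|)$, which proves (iv). Finally, outside the catenoidal parts, the tangent planes and area elements of $\hat S$ are within $O(\ell)$ of those of $S$. After dilation by $1/\ell$, each catenoidal part converges as a varifold to a flat disc in $P$, again because $s/\ell\to0$. This proves (ii). \qed

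\subsection{Proof of Lemma \ref{LEMpersist}}\label{APPpersist}

Define $\mathcal H_{g'}(u)$ as in the proof of Lemma \ref{LEMcross}, starting from the mean curvature of $\iota_u$ for $g'$. The normal graph, the transport and the final projection are still those of $g$. The Levi-Civita connection of $g'$ is that of $g$ plus a continuous tensor of size $O(\|g'-g\|_{C^1})$. Accordingly, we write
$$
\mathcal H_{g'}=\mathcal A_{g'}+\mathcal B_{g'} ,
$$
where $\mathcal B_{g'}$ is the contribution of this tensor.

Near $0$, the map $\mathcal B_{g'}$ is continuous from $C^1$ to $C^0$, and it is bounded by $O(\|g'-g\|_{C^1})$. The operator $\mathcal A_{g'}$ is quasilinear. Its coefficients are smooth functions of $x$, $u$, $\nabla u$ and of the value of $g'$ at $\iota_u(x)$. Hence it is a $C^1$ map from a neighborhood of $0$ in $W^{2,p}$ to $L^p$. As $g'\to g$ in $C^1$, it converges to $\mathcal H_g$ uniformly, together with its derivative.

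We have $\mathcal H_g(0)=0$, and $d\mathcal H_g(0)$ is the Jacobi operator, which is invertible by strict stability. We may assume that $\rho$ is small. Let $B$ be the closed ball of radius $\rho$ in $W^{2,p}$. By the inverse function theorem, there is $\rho'>0$ such that, for all $g'$ close to $g$, the map $\mathcal A_{g'}$ has a continuous inverse from the ball of radius $\rho'$ in $L^p$ into $B$.

For $g'$ close enough to $g$, the map $u\mapsto\mathcal A_{g'}^{-1}\bigl(-\mathcal B_{g'}(u)\bigr)$ thus sends $B$ to itself. It is continuous for the $C^1$ topology, for which $B$ is compact. By Schauder's theorem it has a fixed point, which solves $\mathcal H_{g'}(u)=0$. If $g'$ is smooth, then $u$ is smooth by elliptic regularity. \qed

\end{document}
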